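\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\li}{Li}
\DeclareMathOperator{\sgn}{sgn}

\title{Irrational Kontsevich weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that some Lie graphs have irrational Kontsevich weight, and that Kontsevich's star product is not rational. This answers three questions of Felder and Willwacher. The reason is that no number field contains all the numbers $\zeta(a,b)/\pi^{a+b}$ with $a+b$ even.
\end{abstract}
\maketitle

\section{Introduction and the main result}
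Felder and Willwacher \cite{FW} posed three questions about Kontsevich's quantization formula \cite{K} with the harmonic propagator.
\begin{question}[strong version]
Do all Kontsevich graphs have rational weight?
\end{question}
\begin{question}[strong Lie version]
Do all Lie graphs have rational weight?
\end{question}
\begin{question}[weak version]
Can the universal star product be written with rational coefficients, if the Jacobi identity may be used?
\end{question}
They found a Lie graph whose weight is $\zeta(3)^2/\pi^6$ up to rationals. This would settle the first two questions if that number were known to be irrational. Our result needs no such hypothesis.

\begin{thm}\label{thm:main}
The answer to all three questions is no. More precisely:
\begin{enumerate}
\item[(a)] No number field contains the weights of all Lie graphs. These weights span a $\Q$-vector space of infinite dimension.
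\item[(b)] No number field contains all the numbers $\kappa_{kl}$ of Section \ref{sec:star}. Each $\kappa_{kl}$ is a Taylor coefficient of the star product of two monomials, for a polynomial Poisson structure on $\R^8$ with integer coefficients.
\end{enumerate}
\end{thm}

Both parts rest on a statement about double zeta values.

\begin{thm}\label{thm:zeta}
No number field contains all the numbers $\zeta(a,b)/\pi^{a+b}$ with $a\ge2$, $b\ge1$ and $a+b$ even.
\end{thm}

Banks, Panzer and Pym \cite{BPP} proved that every weight is a rational combination of multiple zeta values divided by powers of $2\pi i$, and found $\zeta(3)^2/\pi^6$ in the star product itself. They noted that all these normalized values might, for all that was known, lie in $\Q[i]$. Theorem \ref{thm:zeta} excludes this. For the logarithmic propagator, Ritland \cite{R} showed that the weights span all normalized multiple zeta values; see also \cite{Ba}.

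We do not exhibit a particular irrational weight, and we do not prove that any weight is transcendental. The irrationality of $\zeta(3)/\pi^3$ remains open, cf.\ \cite{L}.

\section{Preliminaries and definitions}
\subsection{Graphs and weights}
We only need graphs with two type II vertices, placed at $0$ and $1$. The $m$ type I vertices move in the upper half-plane $\HH$, and each has two outgoing edges, with no loops or double edges. The graph is a \emph{Lie graph} if no type I vertex has more than one incoming edge. Put
\[
\phi(z,w)=\frac1{2\pi}\arg\frac{z-w}{\bar z-w},\qquad
\theta_a(z)=\phi(z,a)=\frac1\pi\arg(z-a)\quad(a=0,1).
\]
The \emph{weight} of a graph is $\int_{\HH^m}\bigwedge d\phi(z,w)$, with one factor for each edge $z\to w$. The forms $d\phi$ extend smoothly to Kontsevich's compactified configuration spaces \cite{K}. Hence their products converge absolutely against bounded functions, and we use Fubini's theorem freely.

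The coefficient of $\hbar^m$ in $g\star h$ is $1/m!$ times a weighted sum over labelled graphs. One places the Poisson bivector at each type I vertex, $g$ at $0$ and $h$ at $1$, and each edge differentiates its target. Other normalizations rescale $\hbar$ by a rational number.

\subsection{Multiple zeta values}
We write $\zeta(a_1,\dots,a_r)=\sum_{n_1>\dots>n_r>0}n_1^{-a_1}\cdots n_r^{-a_r}$ for $a_1\geq2$. This value has depth $r$ and weight $\sum a_j$. We use two known theorems.

The \emph{parity theorem} \cite{T,IKZ} concerns values of depth at least two whose weight and depth have opposite parity. Such a value is a rational combination of products of values of lower depth, of the same total weight.

The second is Feldman's \emph{transcendence measure} for $\pi$, in the form of \cite[Theorem 2]{NW}. Let $0\ne R\in\Z[X]$ have degree at most $d$, and let $L\ge3$ bound the sum of the absolute values of its coefficients. Then
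\begin{equation}\label{eq:NW}
\log|R(\pi)|\ge-2\cdot10^6\,d\,(\log L+d\log d)(1+\log d).
\end{equation}

\subsection{Cotangent integrals}
Let $\ell(x)=\frac1\pi\log(2\sin\pi x)$, so that $\ell'(x)=\cot\pi x$ and $\int_0^1\ell=0$. For $Q\in\Q[x,y]$ put
\[
V(Q)=\iint_{0<x<y<1}Q(x,y)\cot\pi x\cot\pi y\,dx\,dy,\qquad c_j=\int_0^1x^j\cot\pi x\,dx.
\]
Call $Q$ \emph{admissible} if it is divisible by $x(1-y)$; then $V(Q)$ converges absolutely. In general we restrict the variables to $[\epsilon,1-\epsilon]$. The result is a polynomial in $\ell(\epsilon)$ up to $O(\epsilon\log^2\epsilon)$, and we take its constant term. Clearly
\begin{equation}\label{eq:sym}
V(x^jy^k)+V(x^ky^j)=c_jc_k,\qquad V(Q(x,y))=V(Q(1-y,1-x)).
\end{equation}
For even $j$, the substitution $x\mapsto1-x$ shows that $c_j$ is a rational combination of $c_0,\dots,c_{j-1}$. Integration by parts gives $c_1=0$. Thus $c_0=c_1=c_2=0$, while $c_3=\int_0^1x(x-\frac12)(x-1)\cot\pi x\,dx>0$.

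\section{The strategy}
The cotangent integrals connect the graphs with the zeta values.
\begin{enumerate}
\item For $a+b$ even, $\zeta(a,b)/\pi^{a+b}$ is a rational combination of $1$ and of integrals $V(Q)$ with $Q$ admissible (Appendix \ref{app:zeta}).
\item Each such $V(Q)$ is a rational combination of weights of Lie graphs (Section \ref{sec:lie}).
\item Each $V(Q)$ lies in the field generated by the $\kappa_{kl}$ (Section \ref{sec:star}).
\item If Theorem \ref{thm:zeta} fails, a certain family of integrals $\iint S^2$ consists of polynomials in $\pi$. The box principle makes one of them positive but too small for \eqref{eq:NW} (Section \ref{sec:arith}).
\end{enumerate}
Several ideas in the last step have earlier sources. Positivity replaces a zero estimate in the work of Zudilin \cite{Z} and Brown \cite{Br}, and in Fauzan's proof that $\zeta(5)$ is irrational (see \cite{FLSZ}). Fischler \cite{Fi} applied Siegel's lemma to zeta values. The logarithmic saving in Lemma \ref{lem:den} is a standard device for $G$-functions \cite{A}, and the gain from using more than one variable is familiar from \cite{CDT}.

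As in \cite{FW}, we write $A\sim B$ if $A=pB+q$ with $p,q\in\Q$ and $p\ne0$.

\section{The Lie graphs}\label{sec:lie}
A \emph{chain graph} is a Lie graph of the following shape, where $e_j\in\{0,1\}$:
\[
\begin{array}{ccccccc}
v_1&\to&v_2&\to\ \cdots\ \to&v_{m-1}&\to&v_m\\
\downarrow&&\downarrow&&\downarrow&&\swarrow\ \searrow\\
e_1&&e_2&&e_{m-1}&&0\qquad1
\end{array}
\]
The graph of \cite{FW} is the one with $e_1\cdots e_6=000011$. Let $\mathcal W$ be the $\Q$-span of the weights of chain graphs. It contains $\Q$, since for $m=1$ the weight is $\pm\frac12$.

\begin{prop}\label{prop:lie}
If $Q$ is admissible, then $V(Q)\in\mathcal W$.
\end{prop}

\subsection{Integration over the first vertices}
Let $\pi\alpha,\pi\beta,\pi\gamma$ be the angles of the triangle $(0,1,z)$ at $0$, $1$ and $z$. Thus $\alpha=\theta_0$, $\beta=1-\theta_1$ and $\alpha+\beta+\gamma=1$. The pair $(\alpha,\beta)$ identifies $\HH$ with $\triangle=\{\alpha,\beta,\gamma>0\}$. For $\sigma\in\{\alpha,\beta\}$ put
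\[
(T_\sigma f)(w)=\int_{z\in\HH}f(z)\,d\sigma(z)\wedge d_z\phi(z,w).
\]
Integrating out $v_1,v_2,\dots$ in turn shows that the weights of chain graphs are, up to sign, the numbers $\int_\HH(T_{\sigma_{m-1}}\cdots T_{\sigma_1}1)\,d\alpha\wedge d\beta$.

Let $P\in\Q[\alpha,\beta]$. Stokes' theorem gives
\[
T_\alpha\p_\alpha P+T_\beta\p_\beta P=\int_0^1P(t,1-t)\,dt-P.
\]
The two terms come from the semicircle at infinity and a small circle around $w$; the real axis does not contribute, since $d_z\phi$ vanishes along it. By induction on the degree, $P$ is a rational combination of functions $T_{\sigma_k}\cdots T_{\sigma_1}1$. Hence
\begin{equation}\label{eq:TT}
\int_\HH(T_\alpha T_\beta P+T_\beta T_\alpha P)\,d\alpha\wedge d\beta\in\mathcal W.
\end{equation}

\subsection{Integration over the last two vertices}
For a two-form $\Omega$ let $H\Omega$ be the one-form $\int_w\Omega(w)\,d_z\phi(z,w)$. Then $\int(T_\sigma f)\,\Omega=\int f\,d\sigma\wedge H\Omega$. Let $*$ be the Hodge star. The following lemma is proved in Appendix \ref{app:int}.

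\begin{lemma}\label{lem:H}
Let $\mu$ be a real one-form on $\HH$, smooth up to $\R\setminus\{0,1\}$ and with zero pullback to it. Suppose that $d{*\mu}=0$, that $d\mu$ is integrable, that $\mu\to0$ at infinity, and that $\mu=O(|\log|z-a||)$ near $a=0,1$. Then $H(d\mu)=\mu$.
\end{lemma}

The lemma applies to $\nu=\alpha\,d\beta-\beta\,d\alpha$, because $\alpha$ and $\beta$ are harmonic. So $H(d\alpha\wedge d\beta)=\nu/2$.

For the next vertex we need two dilogarithms. By the law of sines,
\[
r_0:=\tfrac1\pi\log|z|=\ell(\beta)-\ell(\gamma),\qquad r_1:=\tfrac1\pi\log|1-z|=\ell(\alpha)-\ell(\gamma).
\]
The functions $r_0+i\alpha$ and $r_1-i\beta$ are holomorphic, so $*d\alpha=-dr_0$ and $*d\beta=dr_1$. Define
\[
D=-\int_0^\alpha\!\ell-\int_0^\beta\!\ell-\int_0^\gamma\!\ell,\qquad
\rho=\frac1{\pi^2}\Re\int_0^z\bigl(\log t\,d\log(1-t)-\log(1-t)\,d\log t\bigr).
\]
Both functions are bounded. We have $D=0$ on the boundary, $\rho(0)=0$ and $\rho(1)=\frac13$. Near $a=0,1$, both $D$ and $\rho-\rho(a)$ are $O(|z-a|\,|\log|z-a||)$. From $dD=-r_1d\alpha-r_0d\beta$ and $d\rho=r_0dr_1-r_1dr_0+\nu$ we get
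\begin{equation}\label{eq:hodge}
d\rho+*dD=\nu.
\end{equation}
Now put
\[
\mu_\alpha=\alpha\nu-\rho\,d\alpha+D\,{*d\alpha},\qquad
\mu_\beta=\beta\nu-(\rho-\tfrac13)\,d\beta+D\,{*d\beta}.
\]
Using \eqref{eq:hodge} and $d(\sigma\nu)=3\,d\sigma\wedge\nu$, we find
\[
d\mu_\sigma=3\,d\sigma\wedge\nu-\nu\wedge d\sigma=4\,d\sigma\wedge\nu,\qquad
d{*\mu_\sigma}=d\sigma\wedge*\nu-\nu\wedge*d\sigma=0.
\]
Lemma \ref{lem:H} gives $H(d\sigma\wedge\nu/2)=\mu_\sigma/8$. So the integral \eqref{eq:TT} equals $\frac18\int P\,(d\beta\wedge\mu_\alpha+d\alpha\wedge\mu_\beta)$. The terms containing $\rho$ cancel, and the polynomial terms integrate to a rational number. Also
\[
d\beta\wedge*d\alpha=d\alpha\wedge*d\beta=d\alpha\wedge dr_1=\cot\pi\gamma\,d\alpha\wedge d\beta .
\]
Therefore
\begin{equation}\label{eq:Dcot}
\iint_\triangle P\,D\cot\pi\gamma\,d\alpha\,d\beta\in\mathcal W\qquad\text{for all }P\in\Q[\alpha,\beta].
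\end{equation}

\subsection{Proof of Proposition \ref{prop:lie}}
Substitute $x=\alpha$ and $y=1-\beta$. Then $Q$ becomes divisible by $\alpha\beta$. Let $\p=\p_\alpha-\p_\beta$, and take $P=\p^2Q$ in \eqref{eq:Dcot}. We integrate by parts twice along each segment $\gamma=\text{const}$. There are no boundary terms, since $Q$ and $D$ vanish at both ends. Finally
\[
\cot\pi\gamma\;\p^2D=-\cot\pi\gamma\,(\cot\pi\alpha+\cot\pi\beta)=\cot\pi\alpha\cot\pi\beta-1.
\]
Hence the integral \eqref{eq:Dcot} is $\sim V(Q)$. \qed

\section{The star product}\label{sec:star}
Let $\{\,,\}_0$ be the standard bracket on $\R^6$, with coordinates $q_1,q_2,q_3,p_1,p_2,p_3$. For $k,l\ge0$ put $f=q_1^3q_2^k$ and $f'=p_1^3q_3^l$. Add two coordinates $t,t'$ and declare $t-f$ and $t'-f'$ central. The resulting Poisson bivector on $\R^8$ is
\[
\sum_a\p_{q_a}\wedge\p_{p_a}+\p_t\wedge X_f+\p_{t'}\wedge X_{f'}+\{f,f'\}_0\,\p_t\wedge\p_{t'},\qquad X_f=\{f,\cdot\}_0 .
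\]
Let $\kappa_{kl}$ be the coefficient of $\hbar^{k+l+3}$ in $(t'p_2^kp_3^l\star t)(0)$.

\begin{prop}\label{prop:star}
The field generated by the numbers $\kappa_{kl}$ contains all $V(Q)$.
\end{prop}

\subsection{The graphs that contribute}
We evaluate at the origin, so every variable must be differentiated away. The bivector does not depend on $t$ or $t'$. Hence exactly one edge carries $\p_t$, and it ends at $1$; exactly one carries $\p_{t'}$, and it ends at $0$. These two edges cannot start at the same vertex: removing $q_1^2p_1^2$ from $\{f,f'\}_0$ would require a double edge.

So there are a vertex $z$ carrying $\p_t\wedge X_f$ and a vertex $w$ carrying $\p_{t'}\wedge X_{f'}$. All other type I vertices carry the constant bivector and have no incoming edge; we call them wedges. The second edge of $w$ cannot end at $0$, so it carries $\p_{q_1}$ and ends at $z$. The second edge of $z$ ends at $0$ or at $w$. The wedges join the pairs $(z,w)$, $(z,0)$ and $(w,0)$, in the following numbers:
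\[
\begin{array}{c|c|l}
\text{second edge of }z&\text{wedges}&\text{numerical factor}\\\hline
z\to0&2,\ k-1,\ l&-9k^2\cdot2!\,(k-1)!\,l!=-18k\cdot k!\,l!\\
z\to w&1,\ k,\ l&-36\cdot k!\,l!
\end{array}
\]
The first row is absent if $k=0$. We have used that $n$ identical wedges contribute $(n!)^2$ from the derivatives and $1/n!$ from the labelling.

Integrating out a wedge over $(z,w)$ gives the function
\begin{equation}\label{eq:wedge}
b=\int_vd_v\phi(v,z)\wedge d_v\phi(v,w)=\tfrac1\pi\arg(z-\bar w)-\tfrac12,
\end{equation}
see Appendix \ref{app:int}. Put $x=\theta_0(z)$ and $y=\theta_0(w)$. The other two kinds of wedge give $x-\frac12$ and $y-\frac12$. Since $d\phi(z,w)=d\phi(w,z)+db$, the two rows combine to
\[
\kappa_{kl}\sim\int_{\HH^2}d(Pb^2)\wedge d\theta_1(z)\wedge d\phi(w,z)\wedge dy,\qquad P=(x-\tfrac12)^k(y-\tfrac12)^l.
\]

\subsection{Reduction to a double integral}
Use the coordinates $x$, $y$, $s=\log|w/z|$ and $\theta_1(z)\in(x,1)$. The last one occurs only through $d\theta_1(z)$, and integrating it out gives a factor $1-x$. Put
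\[
A_\pm=\frac1\pi\arctan\Bigl(\tanh\frac s2\,\cot\frac{\pi(y\pm x)}2\Bigr).
\]
Then $\frac1\pi\arg(w-\bar z)=\frac12(1+y-x)-A_+$, and the differential of $\frac1\pi\arg(w-z)$ is given by the same formula with $x$ replaced by $-x$. Thus
\[
b=A_++\tfrac12(x-y),\qquad d\phi(w,z)=\tfrac12(dy-dA_+-dA_-).
\]
Expand the integrand in $A_\pm$. The terms of even total degree vanish, by the symmetry $s\mapsto-s$. As $s\to\pm\infty$ the functions $A_\pm$ tend to piecewise linear functions of $x,y$. So the terms involving only one of $A_+,A_-$ contribute rational numbers. This leaves
\[
\kappa_{kl}\sim\int(1-x)\,d(PA_+^2)\wedge dA_-\wedge dy.
\]
Let $R\in\Q[x,y]$ be any polynomial with $\p_xR=P$, and put $\tilde R=(1-x)P+R$. Modulo $dy$,
\[
(1-x)\,d(PA_+^2)=d(\tilde RA_+^2)-R\,d(A_+^2).
\]
The first term contributes a rational number. To see this, fix $y$ and apply Stokes' theorem on the strips $0<x<y$ and $y<x<1$. At $x=0$ and $x=1$ we have $A_+=A_-$, so these boundary terms are polynomials in $y$, as are those at $s=\pm\infty$. As $x\to y$, the measure $\p_sA_-\,ds$ concentrates at $s=0$, where $A_+=0$; so there is no contribution from $x=y$. Hence
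\begin{equation}\label{eq:RJ}
\kappa_{kl}\sim\iint_{[0,1]^2}RJ\,dx\,dy,\qquad J=\int_\R\bigl(\p_x(A_+^2)\,\p_sA_--\p_s(A_+^2)\,\p_xA_-\bigr)ds.
\end{equation}
Every polynomial is a rational combination of such $R$. The kernel $J$ is computed in Appendix \ref{app:J}:

\begin{lemma}\label{lem:J}
For fixed $x\in(0,1)$, the function $J$ is continuous in $y\in[0,1]$ and vanishes at $y=0,1$. For $y\neq x$,
\[
\p_yJ=\cot\pi x\,\bigl((1_{x<y}-y)\cot\pi y-(1-x-y)\cot\pi(x+y)\bigr).
\]
\end{lemma}

Now let $P\in\Q[x,y]$ be arbitrary. Integrate $\iint J\,\p_yP$ by parts in $y$, and in the second term of $\p_yJ$ take the fractional part $\{x+y\}$ as the new variable. It follows that the $\Q$-span of $1$ and the $\kappa_{kl}$ contains
\[
\Psi(P)=\iint_{[0,1]^2}(1_{x<y}-y)\bigl(P(x,y)-P(x,\{y-x\})\bigr)\cot\pi x\cot\pi y\,dx\,dy.
\]
This converges absolutely. The coefficient of the two cotangents is a polynomial $Q_+$ divisible by $x(1-y)$ for $x<y$, and a polynomial $Q_-$ divisible by $y(1-x)$ for $y<x$. If $W$ is the linear map with $W(x^jy^k)=c_jc_k$, then
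\begin{equation}\label{eq:Psi}
\Psi(P)=V(Q_+-Q_-)+W(Q_-).
\end{equation}

\subsection{Proof of Proposition \ref{prop:star}}
Let $K\subset\R$ be the field generated by the $\kappa_{kl}$, and write $\equiv$ for congruence in the $\Q$-vector space $\R$ modulo $K$. We prove by induction on $n$ that $V(Q)\in K$ for $\deg Q\le n$, and that $c_jc_k\in K$ for $j+k\le n+1$. For $n=-1$ this holds because $c_0=0$. In the induction step we must show that
\[
v_l=V(x^{n-l}y^l)\quad\text{and}\quad m_l=c_{n-l}c_{l+1}\qquad(0\le l\le n)
\]
lie in $K$. By \eqref{eq:sym}, $v_l\equiv-v_{n-l}$ and $v_l\equiv(-1)^nv_{n-l}$.

If $n$ is even, this gives $v_l\equiv0$. One of the indices in $m_l$ is even, so $m_l\equiv0$ as well.

Let $n$ be odd. Take $P=x^{n-j}(x+y)^j$ with $1\le j\le n$. Up to terms of lower degree,
\[
Q_+-Q_-=x^{n-j}\bigl((x+y)^j-(j+1)y^j\bigr),\qquad Q_-=-x^{n-j}y\bigl((x+y)^j-y^j\bigr).
\]
So \eqref{eq:Psi} gives
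\begin{equation}\label{eq:rec}
j\,v_j\equiv\sum_{l<j}\binom jl(v_l-m_l),\qquad1\le j\le n.
\end{equation}
Since $\sum_l\binom nlv_l\equiv0$, $v_n\equiv-v_0$ and $m_n=0$, the case $j=n$ reads
\begin{equation}\label{eq:v0}
(n+1)\,v_0\equiv\sum_l\binom nlm_l.
\end{equation}
If one index in $m_l$ is at most $2$, then $m_l=0$. For $n\le3$ this is always so, and \eqref{eq:v0} and \eqref{eq:rec} give $v_j\equiv0$ for all $j$.

Let $n\ge5$. If both indices $j,k$ in $m_l$ are at least $4$, then $m_l=(c_3c_j)(c_3c_k)/c_3^2\in K$ by induction. Hence $m_l\equiv\delta_l\,m_2$, where $\delta_l=1$ for $l\in\{2,n-3\}$ and $\delta_l=0$ otherwise. By \eqref{eq:v0} and \eqref{eq:rec} we have $v_j\equiv\lambda_jm_2$, with the rational numbers
\[
\lambda_0=\frac1{n+1}\sum_l\binom nl\delta_l\ge1,\qquad\lambda_j=\frac1j\sum_{l<j}\binom jl(\lambda_l-\delta_l).
\]
Here $\lambda_1=\lambda_0$. For $j\geq2$ it follows inductively that $\lambda_j\ge\lambda_1\geq1$: all terms in the sum are nonnegative, and the term $l=1$ is $j\lambda_1$. Now $0\equiv v_0+v_n\equiv(\lambda_0+\lambda_n)m_2$ forces $m_2\equiv0$. Hence all $m_l$ and $v_l$ lie in $K$. \qed

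\section{The double zeta values}\label{sec:arith}
We now prove Theorem \ref{thm:zeta}. Suppose that a number field $K$ contains all the numbers in question. Adjoin $i$ and $\zeta(3)/\pi^3$. The identity $\zeta(a)\zeta(b)=\zeta(a,b)+\zeta(b,a)+\zeta(a+b)$ shows that $K$ is still a number field, and that it contains all $\zeta(a)/\pi^a$. By the parity theorem:
\begin{itemize}
\item[($*$)] Every multiple zeta value of weight $k$ and depth at most two lies in $K\pi^k$. The same holds in depth three when $k$ is even.
\end{itemize}
We fix a large power $N$ of $16$, and take $n$ sufficiently large in terms of $N$ and $K$. Constants denoted $C$ depend only on $[K:\Q]$. Constants denoted $c$ may depend on $N$, but not on $n$.

\subsection{A family of integrals}
For $0<x<1$ put
\[
u=\log\frac x{1-x},\qquad F_a=-\li_a(-e^u).
\]
Then $\p_u=x(1-x)\p_x$, $\p_uF_a=F_{a-1}$ and $F_0=x$. A \emph{monomial} is a function $G=u^jF_{a_1}\cdots F_{a_r}$ with $0\le r\le2$ and all $a_k\ge1$. Its weight is $j+\sum a_k$. We can write
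\begin{equation}\label{eq:dG}
\p_uG=G_0+xG_1,
\end{equation}
where $G_0,G_1$ are integer combinations of monomials of weight one less, and those in $G_1$ have one factor $F_a$ fewer than $G$. Appendix \ref{app:assoc} derives the following from ($*$).

\begin{lemma}\label{lem:per}
For a monomial $G$ of weight $k$, the integral $\int_0^1G\,dx$ is a polynomial in $\pi$ of degree at most $k$ with coefficients in $K$.
\end{lemma}

\subsection{Denominators}
\begin{lemma}\label{lem:den}
There is a positive integer $\Delta\le e^{Cn\log N}$ with the following property. For $k<2n$ and any monomial $G$ of weight less than $4N$, the number $\Delta\int_0^1x^kG\,dx$ is an integer combination of the integrals $\int_0^1G'dx$ over monomials $G'$ of weight less than $4N$. The coefficients are at most $c\Delta$ in absolute value.
\end{lemma}
\begin{proof}
Integrate by parts, using the primitive $(x^{k+1}-x)/(k+1)$ of $x^k-\frac1{k+1}$. By \eqref{eq:dG},
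\[
\int_0^1x^kG\,dx=\frac1{k+1}\int_0^1\Bigl(G+\sum_{l=0}^{k-1}x^lG_0+\sum_{l=1}^kx^lG_1\Bigr)dx.
\]
Iterating, we get a combination of the $\int G'dx$ with coefficients bounded by $c$. Each coefficient is an integer combination of fractions $1/(n_1\cdots n_r)$ with $r\le4N$ and $2n\ge n_1\ge\dots\ge n_r\ge1$. At most two of the relations $n_j\ge n_{j+1}$ are equalities, because an equality uses up a factor $F_a$.

Let $\Delta$ be the least common multiple of these products. The primes $p\le\sqrt{2n}$ contribute $o(n)$ to $\log\Delta$. A larger prime occurs with exponent at most $2+\min(4N,\lfloor2n/p\rfloor)$. With Chebyshev's function $\vartheta(t)=\sum_{p\le t}\log p=O(t)$, we get
\[
\log\Delta\le o(n)+2\vartheta(2n)+\sum_{l\le4N}\vartheta(2n/l)\le Cn\log N.\qedhere
\]
\end{proof}

\subsection{A small function}
Let $\mathcal B$ be the family of the $nN^2$ functions
\[
x^ku^jF_a,\qquad0\le k<n,\quad0\le j<N,\quad1\le a\le N.
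\]
They are linearly independent. Indeed, in terms of $z=-e^u$, a relation would be one between the functions $\log^j(-z)\li_a(z)$ over $\C(z)$. Monodromy around $0$ separates the powers of the logarithm. Monodromy around $1$ then separates the $\li_a$, since it changes $\li_a$ by a nonzero multiple of $\log^{a-1}z$.

Put $T=N^{5/4}n$, which is a multiple of $N$.

\begin{lemma}\label{lem:E}
There is a subspace $E\subset L^2(0,1)$ of dimension at most $(2\log_2N+5)T$ such that each $\varphi\in\mathcal B$ lies within $c\,3^n(2/3)^T$ of $E$.
\end{lemma}
\begin{proof}
View $\varphi$ as a function of $u$, with $x=1/(1+e^{-u})$. On the disk $|u|\le\frac32$ it is holomorphic and bounded by $c$. On the half-planes $\pm\Re u\ge\frac12$ we have $|x|\le3$. Since $F_a(u)+(-1)^aF_a(-u)$ is a polynomial of degree $a$, on each half-plane
\[
\varphi=\sum_{l<2N}u^lf_l(e^{\mp u}),
\]
where $f_l$ is holomorphic in the unit disk and $|f_l(q)|\le c\,3^n$ for $|q|\le e^{-1/2}$.

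Cut the real $u$-line into $[-1,1]$, the intervals $\pm[2^j,2^{j+1}]$ for $0\le j<\log_2N$, and two tails. On each bounded interval, replace $\varphi$ by its Taylor polynomial in $u$ of degree less than $T$ at the midpoint. The error is at most $c\,3^n(2/3)^T$. This follows from Cauchy's estimate, on the disk $|u|\le\frac32$ for the first interval and on the disk of radius $2^j$ for the others.

On the tails $|u|\ge N$, replace each $f_l$ by its Taylor polynomial of degree less than $T/N$. The error is at most $c\,3^ne^{-T/2}|u|^{2N}$. Here $e^{-1/2}<\frac23$, and $u^{2N}$ is square integrable for $dx$.

Each of the $2\log_2N+1$ bounded intervals uses $T$ functions, and each tail uses $2T$.
\end{proof}

\begin{lemma}\label{lem:S}
There are integers $m_{\varphi\psi}$, not all zero, with $|m_{\varphi\psi}|<2^n$, such that $S(x,x')=\sum_{\varphi,\psi\in\mathcal B}m_{\varphi\psi}\,\varphi(x)\psi(x')$ satisfies
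\[
0<\iint_{[0,1]^2}S^2\,dx\,dx'\le e^{-T/2}.
\]
\end{lemma}
\begin{proof}
Consider the $2^{N^4n^3}$ such sums with all coefficients in $\{1,\dots,2^n\}$. The elements of $\mathcal B$ have norm at most $c$. So the orthogonal projections of these sums to $E\otimes E$ lie in a ball of radius $cn^22^n$. We may assume $T\ge20n$. This ball can then be covered by at most
\[
\bigl(3cn^22^n(3/2)^T\bigr)^{(\dim E)^2}\le2^{T(\dim E)^2}
\]
balls of radius $(2/3)^T$. For large $N$,
\[
T(\dim E)^2\le(2\log_2N+5)^2N^{15/4}n^3<N^4n^3.
\]
So two of the projections lie in the same small ball. Let $S$ be the difference of the two sums. Lemma \ref{lem:E} gives $\|S\|\le cn^26^n(2/3)^T\le e^{-T/4}$. Finally $S\ne0$ by linear independence.
\end{proof}

\subsection{Proof of Theorem \ref{thm:zeta}}
A product of two elements of $\mathcal B$ has the form $x^kG$ of Lemma \ref{lem:den}. Hence $\Delta^2\iint S^2$ is an integer combination of the products $\int G\,dx\int G'dx$, with coefficients at most $e^{Cn\log N}$ in absolute value. These products form a finite set that does not depend on $n$. By Lemma \ref{lem:per} each is a polynomial in $\pi$ over $K$ of degree at most $8N$.

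Clear the denominators of these finitely many polynomials. We obtain a polynomial $R_0$ over the ring of integers of $K$, of degree at most $8N$, with
\[
0<R_0(\pi)\le e^{Cn\log N-T/2}.
\]
All conjugates of its coefficients are bounded by $e^{Cn\log N}$. Let $R\in\Z[X]$ be the product of the conjugates of $R_0$. It is nonzero and has degree at most $CN$. It satisfies $\log|R(\pi)|\le Cn\log N-T/2$, and we may take $\log L=Cn\log N$ in \eqref{eq:NW}. This gives
\[
N^{5/4}n=T\le C\,nN\log^2N,
\]
which is false for large $N$. \qed

\section{Putting everything together}
Suppose that a number field contains the weights of all Lie graphs, or all the numbers $\kappa_{kl}$. By Proposition \ref{prop:lie} or \ref{prop:star}, it contains $V(Q)$ for every admissible $Q$. By Lemma \ref{lem:zeta} it then contains all $\zeta(a,b)/\pi^{a+b}$ with $a+b$ even. This contradicts Theorem \ref{thm:zeta}.

Gluing two Lie graphs along their type II vertices gives a Lie graph and multiplies the weights. So the span of the weights is a subring of $\R$. It is not a number field, and hence its dimension is infinite. Finally, a rational formula for the universal star product would make every $\kappa_{kl}$ rational. This proves Theorem \ref{thm:main}. \qed

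\appendix

\section{Cotangent integrals and double zeta values}\label{app:zeta}
\begin{lemma}\label{lem:zeta}
For $a\ge2$, $b\ge1$ and $a+b$ even, $\zeta(a,b)/\pi^{a+b}$ is a rational combination of $1$ and of integrals $V(Q)$ with $Q$ admissible.
\end{lemma}
\begin{proof}
By Euler's formula $\sum_{a=2}^{k-1}\zeta(a,k-a)=\zeta(k)$, we may assume $b\ge2$. Write $e(x)=e^{2\pi ix}$. The periodic Bernoulli functions $B_a(\{x\})=-\frac{a!}{(2\pi i)^a}\sum_{k\ne0}e(kx)k^{-a}$ are continuous for $a\geq2$. Put $f(x,y)=B_a(\{x\})B_b(\{x-y\})$ and $C_{ab}=a!\,b!/(2\pi i)^{a+b}$. Then
\[
f(x,y)-f(0,y)-f(x,0)+f(0,0)=C_{ab}\sum_{k,n\ne0}\frac{(e((k+n)x)-1)(e(-ny)-1)}{k^an^b}.
\]
This function is invariant under $(x,y)\mapsto(1-x,1-y)$. For $0<x<y<1$ it agrees with an admissible polynomial $Q$.

We have $\int_0^1(e(nx)-1)\cot\pi x\,dx=i\sgn n$, and the $L^1$ norm of this integrand is $O(\log(2+|n|))$. So we may integrate term by term over the square:
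\[
V(Q)=\frac{C_{ab}}2\sum_{k,n\ne0}\frac{\sgn(k+n)\sgn n}{k^an^b}=C_{ab}\sum_{k,n>0}\frac{1+(-1)^a\sgn(n-k)}{k^an^b}.
\]
The last sum is $2\zeta(a,b)+\zeta(a+b)$ for odd $a$, and $2\zeta(b,a)+\zeta(a+b)$ for even $a$. This covers all pairs.
\end{proof}

\section{Two integrals over the half-plane}\label{app:int}
Both computations use $d_z\phi(z,w)=\frac1{2\pi}\bigl(d_z\arg(z-w)+d_z\arg(z-\bar w)\bigr)$.

\begin{proof}[Proof of Lemma \ref{lem:H}]
Extend $\mu$ to $\C$ so that it changes sign under pullback by conjugation. The extension is continuous away from $0$ and $1$. Write $\mu=2\Re(f\,dz)$ and $d\mu=h\,d^2z$; then $h(\bar z)=h(z)$. The condition $d{*\mu}=0$ gives $h=4i\,\p_{\bar z}f$. The growth conditions remove the boundary terms at $0$, $1$ and $\infty$ in the Cauchy--Pompeiu formula. Hence $f(z)=\frac1{4\pi i}\int_\C\frac{h(w)}{z-w}\,d^2w$, that is,
\[
\mu=\frac1{2\pi}\int_\C h(w)\,d_z\arg(z-w)\,d^2w=H(d\mu).\qedhere
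\]
\end{proof}

\begin{proof}[Proof of \eqref{eq:wedge}]
The formula is well known; here is a short proof. We have $d_v\phi(v,z)=*dg_z$ with $g_z(v)=\frac1{2\pi}\log|(v-z)(v-\bar z)|$. By Stokes' theorem and a residue at $v=w$,
\begin{align*}
b=\int_\HH dg_z\wedge dg_w&=\int_\R(g_z-g_w)\,dg_w\\
&=\frac1{2\pi^2}\Re\int_\R\log\frac{v-\bar z}{v-\bar w}\Bigl(\frac1{v-w}+\frac1{v-\bar w}\Bigr)dv=\frac12-\frac1\pi\arg(w-\bar z).
\end{align*}
This equals $\frac1\pi\arg(z-\bar w)-\frac12$. The case $w=0$ is the Stokes formula of Section \ref{sec:lie} for $P=\alpha$.
\end{proof}

\section{The kernel $J$}\label{app:J}
We prove Lemma \ref{lem:J}. Put $S_\pm=\sin\pi(y\pm x)$, $C_\pm=\cosh s-\cos\pi(y\pm x)$ and $L=\frac1{2\pi}\log(C_+/C_-)$. Then
\[
\p_sA_\pm=\frac{S_\pm}{2\pi C_\pm},\qquad\p_yA_\pm=\pm\p_xA_\pm=-\frac{\sinh s}{2C_\pm},\qquad\p_sL=-\frac{\sinh s\,\sin\pi x\sin\pi y}{\pi C_+C_-}.
\]
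Since $S_++S_-=2\sin\pi y\cos\pi x$, we find $\p_xA_+\p_sA_--\p_sA_+\p_xA_-=\frac12\cot\pi x\,\p_sL$. So
\[
J=\Theta\cot\pi x,\qquad\Theta=\int_\R A_+\p_sL\,ds=-\int_\R L\,\p_sA_+\,ds.
\]
In the last integral the only singularity is a logarithmic one, at $s=0$ for $y=x$. Hence $\Theta$ is continuous in $y$. It vanishes at $y=0,1$, where $L=0$. For $y\neq x$,
\[
\p_y\Theta=\int_\R(\p_yA_+\p_sL-\p_sA_+\p_yL)\,ds=-\frac1{4\pi}\int_\R\Bigl(\frac{\sinh^2s+S_+^2}{C_+^2}-\frac{\sinh^2s+S_+S_-}{C_+C_-}\Bigr)ds.
\]
By partial fractions in $\cosh s$, the last bracket equals
\[
2\cot\pi(x+y)\,\frac{S_+}{C_+}-\cot\pi y\,\Bigl(\frac{S_+}{C_+}+\frac{S_-}{C_-}\Bigr).
\]
The integrals of $S_\pm/(2\pi C_\pm)=\p_sA_\pm$ over $\R$ are $1-x-y$ and $\sgn(y-x)+x-y$, respectively. Inserting them gives the Lemma. \qed

\section{Monomials and the Drinfeld associator}\label{app:assoc}
We prove Lemma \ref{lem:per}. Put $\omega=du$ and $\eta=dx/(1-x)$. Then $u$ and the $F_a$ are regularized iterated integrals of $\omega,\eta$ from $0$. The word for $u$ contains no $\eta$, and the word for $F_a$ contains one. From \eqref{eq:dG}, $x\omega=\eta$ and $x\eta=\eta-dx$ we get
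\[
\int_0^xG\,dx=xG-\int_0^x(G_0+G_1)\,\eta+\int_0^xG_1\,dx.
\]
Let $x\to1$, take constant terms in $\log(1-x)$, and use induction on the weight. By the shuffle product, it suffices to prove the following claim: a regularized iterated integral from $0$ to $1$ of length $k$, with at most three letters $\eta$, lies in $K\pi^k$.

Let $X+Y+Z=0$. Since $X\omega+Y\eta=X\frac{dx}x+Z\frac{dx}{x-1}$, these integrals are the coefficients of $\Phi(X,Z)$ as a series in $X,Y$. Here $\Phi$ is the Knizhnik--Zamolodchikov associator. Its duality and hexagon relations \cite{D} give
\[
\Phi(X,Z)=e^{\pi iZ}\,\Phi(Z,Y)^{-1}e^{\pi iY}\,\Phi(X,Y)\,e^{\pi iX}.
\]
Moreover $\Phi(X,0)=1$. The coefficient in $\Phi(X,Y)$ of a word of length $k$ with $r$ letters $Y$ is a rational combination of multiple zeta values of weight $k$ and depth at most $r$ \cite{LM}.

Work modulo words with four or more letters $Y$. Call a series \emph{good} if its coefficients in degree $k$ lie in $K\pi^k$ for all $k$. Good series form a ring, which contains the three exponentials above and is stable under $X\mapsto Z$. By ($*$), $\Phi(X,Y)=\Phi_0+\psi$, where $\Phi_0$ is good and each word in $\psi$ has three letters $Y$ and an even number of letters $X$. Hence $\psi(Z,Y)=\psi(-X,Y)=\psi$, and
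\[
\Phi(Z,Y)^{-1}e^{\pi iY}\Phi(X,Y)=\Phi_0(Z,Y)^{-1}e^{\pi iY}\Phi_0(X,Y)-\psi+\psi
\]
is good. So $\Phi(X,Z)$ is good, which is the claim. \qed

\end{document}
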